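\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\demo}{\hfill$\Diamond$}

\title{Linear secret sharing for perfect matchings requires exponential size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the participants of a linear secret sharing scheme be the edges of $K_{n,n}$, and let the qualified sets be the graphs with a perfect matching. It is shown that the shares must be $2^{\Omega(n)}$ times as long as the secret. This holds over every field and for secrets of any length, and it is optimal up to the constant in the exponent. In particular, the monotone span program size of bipartite perfect matching is $2^{\Theta(n)}$. The best earlier lower bound known to us is $n^{\Omega(\log n)}$. The proof uses nested code pairs on Cartesian product point sets, the setting of Galindo, Geil, Hernando and Ruano~\cite{GGHR}, and turns a pair with exponentially large impurity into an obstruction to short schemes.\\

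\noindent {\bf Keywords:} footprint, impure code pair, monotone span program, nested codes, perfect matching, pigeonhole principle, ramp secret sharing, relative minimum distance.
\end{abstract}

\section{Introduction}\label{secintro}
Our subject is the length of nested linear codes
$$C_2\subset C_1\subseteq \prod_{p\in\mathcal P}\F^{\lambda_p},$$
where $\F$ is a field and $\mathcal P$ is the edge set of the complete bipartite graph $K_{n,n}$. Subsets of $\mathcal P$ are called graphs. We write $\ell=\dim C_1-\dim C_2$ for the codimension and $\lambda=\sum_p\lambda_p$ for the length. The question is how small $\lambda/\ell$ can be if the entries of a word on a graph determine its coset modulo $C_2$ when the graph has a perfect matching, and reveal nothing about the coset otherwise. It arises both in secret sharing and in monotone complexity.\\

We begin with secret sharing. A linear scheme is the same thing as a nested pair~\cite{Chen}. One fixes a linear map $\pi:C_1\to\F^\ell$ with kernel $C_2$. A secret is shared by drawing a random word $\vec c$ from its preimage and handing the block $\vec c_p$ to participant $p$. Thus $\lambda$ is the total size of the shares.

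\begin{definition}
A set $A\subseteq\mathcal P$ is \emph{qualified} if every word of $C_1$ that vanishes on $A$ lies in $C_2$. It is \emph{forbidden} if every coset in $C_1/C_2$ contains a word that vanishes on $A$.
\end{definition}

Perfect matching is one of the access structures for which Beimel's survey~\cite{Beimel} asks whether efficient schemes exist. An inefficient one is easy to give. By K\H{o}nig's theorem, a graph has a perfect matching exactly when it meets $A\times B$ for all sets $A$ of left vertices and $B$ of right vertices with $\#A+\#B=n+1$. Write the secret as a random sum with one term for each such pair, and give that term to all edges in $A\times B$. This yields
\begin{equation}\label{equpper}
\lambda/\ell\le n^24^n.
\end{equation}

We turn to monotone complexity. A linear scheme with $\ell=1$ is equivalent to a monotone span program of size $\lambda$~\cite{KW}. For other monotone models, matching is known to be very hard. Formulas need size $2^{\Omega(n)}$, by Raz and Wigderson~\cite{RW}. For circuits, Razborov's bound $n^{\Omega(\log n)}$~\cite{Raz85} was raised to $2^{n^{\Omega(1)}}$ by Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS}. These results do not carry over, since span programs can be far smaller than monotone circuits~\cite{BGW,GKRS}.

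For span programs, superpolynomial bounds for explicit functions were found in~\cite{BGW,Gal}. Exponential ones followed from the lifting theorems of~\cite{RPRC,PR17,PR18,dR}. The functions for which they were obtained encode generation and constraint satisfaction problems, and we know of no efficient monotone reduction from them to matching. Directed $st$-connectivity does reduce to matching, by splitting every vertex in two. The bound of Pitassi and Robere~\cite{PR18} for connectivity therefore gives $\lambda\ge n^{\Omega(\log n)}$ over every field. As far as we know, the gap between this and (\ref{equpper}) has remained open. Our main result closes it.

\begin{theorem}\label{themain}
There are absolute constants $\gamma>0$ and $n_0$ such that the following holds for all $n\ge n_0$, all fields $\F$ and all $\ell\geq1$. Assume that every perfect matching of $K_{n,n}$ is qualified, and that every graph whose matchings have at most $(1-\gamma)n$ edges is forbidden. Then
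$$\lambda\ge \ell\cdot 2^{\gamma n}.$$
\end{theorem}

The proof is phrased in the setting of Galindo, Geil, Hernando and Ruano~\cite{GGHR}. The relative minimum distance $M_1(E_1,E_2)$ of codes $E_2\subset E_1$ is the least Hamming weight $w_H$ of a word in $E_1\setminus E_2$. By evaluating polynomials on a Cartesian product, they obtain pairs of small codimension for which this distance is a product over the factors and exceeds the minimum distance of $E_1$. Such pairs are called impure. In~\cite{GGHR} they serve as secret sharing schemes and quantum codes. Here one serves as a test that no short scheme can pass. We find a word outside $E_2$, necessarily heavy, from which a short scheme could be refuted as soon as certain parts of the word are light. We then show that these parts lie deep inside $E_2$, where the weights are exponentially smaller.

Three further ingredients are known. The rank inequality in Section~\ref{secsize} is that of Razborov~\cite{Raz90} and G\'al~\cite{Gal}; see~\cite{BBPT} for rank arguments with $\ell>1$. The plan of building the matrix from a Nullstellensatz degree bound comes from~\cite{RPRC,PR17,PR18}. The degree bound in Section~\ref{secword} concerns the pigeonhole principle~\cite{Raz98}, and is essentially due to Alekhnovich and Razborov~\cite{AR} and to Mik\v{s}a and Nordstr\"om~\cite{MN}. We prove the versions that we need. The new parts are the code pair and the construction that converts its monomials into matchings.

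Section~\ref{secpair} introduces the impure pair, and Section~\ref{secword} selects the word. Section~\ref{secgraphs} constructs the graphs on which a scheme is tested. Section~\ref{secsize} proves Theorem~\ref{themain} and draws consequences for ramp schemes, sparse graphs and switching networks. Section~\ref{seccon} says what is left open. A $\Diamond$ closes each example.

\section{An impure pair on a Cartesian product point set}\label{secpair}
Extending the field changes neither $\lambda$ and $\ell$ nor the qualified and forbidden sets. Outside the examples we therefore take $\F$ to be algebraically closed. A small case shows the effect that we are after.

\begin{example}\label{exone}
Let $S=\{1,2,4\}\subset\F_7$, and evaluate
$$Q_0=1+X_1X_2+X_1X_3+X_2X_3,\qquad Q_1=X_1+X_2+X_3+X_1X_2X_3$$
on $S^3$. The difference $Q_0-Q_1=\prod_i(1-X_i)$ has weight $8$. At the other $19$ points, $Q_0=Q_1=\frac12\prod_i(1+X_i)\neq0$. Hence $c_0Q_0+c_1Q_1$ has weight at least $19$ whenever $c_0+c_1\ne0$. With $k$ variables the two numbers become $2^k$ and $3^k-2^k$. So two polynomials with no monomial in common can be non-zero and equal at nearly all points.\demo
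\end{example}

Fix a finite set $J$, integers $s_j\ge2$ for $j\in J$, an integer $k\ge1$, and a prime $r$ different from the characteristic with
\begin{equation}\label{eqr}
r\ge 2s_j-1\quad\mbox{for all } j\in J.
\end{equation}
Let $S\subset\F$ be the group of $r$th roots of unity. Our point set is $(S^k)^J$, and $\ev$ denotes evaluation on it. Exponent vectors are read in $\Gamma=(\Z_r^k)^J$. Put
$$B_j=\{0,\ldots,s_j-1\}^k,\qquad B=\prod_{j\in J}B_j\subseteq\Gamma,\qquad Z=\prod_{j\in J}\Z_{s_j}.$$
For $z\in B_j$, let $|z|$ be the integer sum of its entries. Define the surjection $\sigma:B\to Z$ by $\sigma(z)_j=|z_j|\bmod s_j$.

\begin{definition}
For $a\in\Z_{s_j}$, and for a function $c:Z\to\F$, let
$$Q_{j,a}=\sum_{\substack{z\in B_j\\ |z|\equiv a \bmod s_j}}X_{j,1}^{z_1}\cdots X_{j,k}^{z_k},\qquad
G_c=\sum_{\alpha\in Z}c(\alpha)\prod_{j\in J}Q_{j,\alpha_j}=\sum_{z\in B}c(\sigma(z))X^z.$$
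We call $c$ \emph{$d$-balanced} if $\sum_\alpha c(\alpha)f(\alpha)=0$ for every $f:Z\to\F$ that depends on at most $d$ coordinates. Set
\begin{align*}
E_1&=\{\ev(G_c)\mid c:Z\to\F\},\\
E_2&=\{\ev(G_c)\mid \textstyle\sum_\alpha c(\alpha)=0\},\\
E(d)&=\{\ev(G_c)\mid c \mbox{ is $d$-balanced}\}.
\end{align*}
\end{definition}

Monomials with all exponents below $r$ have independent evaluations. Hence $c\mapsto\ev(G_c)$ is injective, and $E(d)\subseteq E_2\subset E_1$, where the last inclusion has codimension one. By $\Supp E(d)$ we mean the set of points at which some word of $E(d)$ is non-zero. The letter $e$ denotes Euler's number.

\begin{theorem}\label{theimpure}
Let $d\ge1$ be an integer. If $k\ge 2e(r-1)\#J/d$, then
$$M_1(E_1,E_2)\ge 2^d\cdot\#\Supp E(d).$$
\end{theorem}
\begin{proof}
Call $\xi\in S^k$ \emph{free} if none of its entries is $1$. There are $(r-1)^k$ free points. Suppose instead that $\xi_i=1$. In the sum defining $Q_{j,a}$, the exponents other than $z_i$ are arbitrary and determine $z_i$. Therefore
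$$Q_{j,a}(\xi)=\prod_{i'\ne i}\big(1+\xi_{i'}+\cdots+\xi_{i'}^{s_j-1}\big).$$
This does not depend on $a$, and we denote it by $q_j(\xi)$. If $\xi_{i'}\neq1$, the corresponding factor is $(\xi_{i'}^{s_j}-1)/(\xi_{i'}-1)$, which is non-zero because $r$ is a prime larger than $s_j$. Let $\beta_j$ be the number of non-free $\xi$ with $q_j(\xi)\ne0$. Counting the points with exactly one entry equal to $1$ gives
\begin{equation}\label{eqbeta}
\beta_j\ge k(r-1)^{k-1}.
\end{equation}

For a point $P=(P_j)_{j\in J}$, let $W$ be the set of $j$ for which $P_j$ is free. Then
\begin{equation}\label{eqvalue}
G_c(P)=\prod_{j\notin W}q_j(P_j)\cdot\sum_{\alpha\in Z}c(\alpha)\prod_{j\in W}Q_{j,\alpha_j}(P_j).
\end{equation}
The points with $W=\emptyset$ show that $M_1(E_1,E_2)\ge\beta$, where $\beta=\prod_j\beta_j$.

If $c$ is $d$-balanced, then (\ref{eqvalue}) vanishes unless $\#W>d$ and $q_j(P_j)\neq0$ for all $j\notin W$. By (\ref{eqbeta}), the number of such points with a given $W$ is
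$$(r-1)^{k\#W}\prod_{j\notin W}\beta_j\le\beta\Big(\frac{r-1}{k}\Big)^{\#W}.$$
For $i>d$ there are at most $(e\#J/d)^i$ sets $W$ of size $i$. Consequently $\#\Supp E(d)\le\beta\sum_{i>d}2^{-i}=\beta2^{-d}$.
\end{proof}

Weights will enter the proof as ranks, through the following form of Blahut's theorem~\cite{Blahut}. Let $A_c$ be the $\Gamma\times\Gamma$ matrix with
$$A_c(x,y)=\begin{cases}c(\sigma(y-x))&\mbox{if } y-x\in B,\\ 0&\mbox{otherwise.}\end{cases}$$

\begin{lemma}\label{lemrank}
We have $\rank A_c=w_H(\ev(G_c))$.
\end{lemma}
\begin{proof}
The characters $(P^y)_{y\in\Gamma}$, for $P\in(S^k)^J$, form a basis of $\F^\Gamma$. They are eigenvectors of $A_c$, since $\sum_yA_c(x,y)P^y=G_c(P)P^x$.
\end{proof}

\section{A heavy word with light parts}\label{secword}
From now on $J$ is the disjoint union of a set $U$ of \emph{pigeons} and a smaller set $V$ of \emph{holes}. We take $s_u=5$ for $u\in U$ and $s_v=15$ for $v\in V$. The two sets are linked by an injective map
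$$\iota:U\times\Z_5\to V\times\Z_{15}.$$
We call $u$ and $v$ adjacent if $\iota(u,a)=(v,b)$ for some $a$ and $b$. A hole is \emph{private} for $I\subseteq U$ if it is adjacent to exactly one member of $I$. The next lemma is a standard expansion estimate, proved in Appendix~\ref{app}.

\begin{lemma}\label{lemexp}
For every $m\ge60000$ one can choose $U$, $V$ and $\iota$ with $\#U=m$ and $\#V\le3m/4$, such that each $I\subseteq U$ of size at most $h=\lfloor m/60000\rfloor$ has at least $\#I$ private holes.
\end{lemma}

\begin{definition}
Let $\alpha\in Z$ and $u\in U$, and write $\iota(u,\alpha_u)=(v,b)$. We say that $\alpha$ \emph{houses} $u$ if $\alpha_v=b$. Given $c:Z\to\F$, its \emph{part} $c_u$ is the function equal to $c$ at the points that do not house $u$, and equal to $0$ elsewhere.
\end{definition}

No point houses all the pigeons, so every term of $G_c$ occurs in some $G_{c_u}$. Even so, $\ev(G_c)$ can lie outside $E_2$ while all its parts give words of $E(d)$.

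\begin{proposition}\label{proword}
Take $\iota$ from Lemma~\ref{lemexp}, and assume that $d=\lfloor h/10\rfloor-6$ is positive. There is a function $c:Z\to\F$ with $\sum_\alpha c(\alpha)=1$ such that $c_u$ is $d$-balanced for all $u\in U$.
\end{proposition}
\begin{proof}
We follow the method of~\cite{AR,MN}. Identify each $\Z_{s_j}$ with an arbitrary subset of $\F$ of size $s_j$, so that $Z$ becomes a Cartesian product in $\F^J$. Fix a monomial ordering on $\F[Y_j\mid j\in J]$. For $I\subseteq U$, let $\mathfrak a_I$ be the vanishing ideal of the points of $Z$ that house all members of $I$. Let $\Delta_I$ be its footprint, that is, the set of monomials that are not leading monomials of elements of $\mathfrak a_I$. Every polynomial $f$ is congruent modulo $\mathfrak a_I$ to a unique linear combination $\rem_I(f)$ of monomials in $\Delta_I$~\cite{CLO}. Footprints are closed under taking divisors. If $I'\subseteq I$, then $\mathfrak a_{I'}\subseteq\mathfrak a_I$ and $\Delta_I\subseteq\Delta_{I'}$.

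We first attach a set of pigeons to each $W\subseteq J$ with $\#W\le h/10$. A \emph{$W$-exit} of $I$ is a pair $(u,v)$ with $u\in I\setminus W$ and $v\in V\setminus W$, such that $u$ is the only member of $I$ adjacent to $v$. Call $I$ \emph{$W$-stuck} if $\#I\le h$ and $I$ has no $W$-exit. Each private hole of such a set lies in $W$ or is adjacent to a pigeon in $W$. Lemma~\ref{lemexp} then gives $\#I\le5\#W\le h/2$. An exit of a union is an exit of one of its members, so the union of two $W$-stuck sets is $W$-stuck. Hence there is a largest $W$-stuck set, which we call $\cl(W)$. The definition and the size bound give
$$\cl(\emptyset)=\emptyset,\qquad W\cap U\subseteq\cl(W),\qquad \cl(W')\subseteq\cl(W)\ \mbox{ for } W'\subseteq W.$$

Let $N$ be a monomial in the variables indexed by $W$. We claim that
\begin{equation}\label{eqrem}
\rem_I(N)=\rem_{\cl(W)}(N)\quad\mbox{whenever } \cl(W)\subseteq I\mbox{ and }\#I\le h.
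\end{equation}
If $I\ne\cl(W)$, then $I$ has a $W$-exit $(u,v)$. Here $u\notin\cl(W)$, as otherwise $(u,v)$ would be a $W$-exit of $\cl(W)$. Put $I'=I\setminus\{u\}$. Choose $a,b$ with $\iota(u,a)=(v,b)$, and let $\rho$ be the substitution $Y_u=a$, $Y_v=b$. If a point houses all of $I'$, then after this change of two coordinates it houses all of $I$. Thus $\rho(\mathfrak a_I)\subseteq\mathfrak a_{I'}$. Since $\rho(N)=N$, we get
$$N-\rho(\rem_I(N))\in\mathfrak a_{I'}\subseteq\mathfrak a_I.$$
The monomials of $\rho(\rem_I(N))$ divide members of $\Delta_I$, so they lie in both $\Delta_I$ and $\Delta_{I'}$. By uniqueness, this polynomial equals both $\rem_I(N)$ and $\rem_{I'}(N)$. Induction on $\#I$ proves (\ref{eqrem}).

The monomials $\prod_jY_j^{i_j}$ with $0\le i_j<s_j$ form a basis for the functions on $Z$. We define a linear form $\Phi$ on this basis. If the variables occurring in $N$ are indexed by $W$ and $\#W\le h/10$, let $\Phi(N)$ be the constant term of $\rem_{\cl(W)}(N)$. Otherwise let $\Phi(N)=0$. Define $c$ by $\Phi(f)=\sum_\alpha c(\alpha)f(\alpha)$. Then $\sum_\alpha c(\alpha)=\Phi(1)=1$.

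Finally, let $f$ depend on at most $d$ coordinates, and let $g$ be $f$ times the indicator function of the points that do not house $u$. Then $g$ depends only on a set $W$ of at most $d+6$ coordinates with $u\in W$. It is therefore a linear combination of basis monomials in these variables. Applying (\ref{eqrem}) to each of them, with $I=\cl(W)$, shows that $\Phi(g)$ is the constant term of $\rem_{\cl(W)}(g)$. As $u\in\cl(W)$, we have $g\in\mathfrak a_{\cl(W)}$. So $\sum_\alpha c_u(\alpha)f(\alpha)=\Phi(g)=0$.
\end{proof}

\section{Graphs defined from boxes}\label{secgraphs}
We now attach a perfect matching $\mu_x$ to each row $x$ of $A_c$, and a graph $H_y$ without large matchings to each column $y$. The aim is that an edge of $\mu_x$ missing from $H_y$ should point to a pigeon that $\sigma(y-x)$ does not house. The difficulty is that $\mu_x$ must use every vertex, including those that are present only for the sake of other rows. We arrange for these to cancel in pairs. We first treat a single $j\in J$ and write $s=s_j$.

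\begin{definition}
A \emph{cell} is a triple $(t,\epsilon,a)\in\Z_r^k\times\{0,1\}^k\times\Z_s$. It is \emph{even} or \emph{odd} according to the parity of $|\epsilon|=\sum_i\epsilon_i$. It \emph{contains} the points $t+z\in\Z_r^k$ for which
$$z\in B_j,\qquad z_i\ge\epsilon_i\mbox{ for all }i,\qquad |z|\equiv a\bmod s.$$
For $x\in\Z_r^k$, the \emph{$x$-trace} of a cell is the set of points of $x+B_j$ that it contains. The $s$ even cells $(x,0,a)$ are the \emph{$x$-terminals}.
\end{definition}

There are $s(2r)^k$ cells, and half of them are even.

\begin{example}
Take $s=2$ and $r=3$ as in Example~\ref{exone}, but $k=1$. The even cell $(t,0,a)$ contains only $t+a$. The odd cell $(t,1,1)$ contains only $t+1$, and $(t,1,0)$ is empty. So each point lies in two even cells and one odd cell. For $x=0$, four cells other than the terminals have a non-empty trace. The cells $(2,0,1)$ and $(2,1,1)$ have trace $\{0\}$, while $(1,0,0)$ and $(0,1,1)$ have trace $\{1\}$.\demo
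\end{example}

\begin{lemma}\label{lemcells}
The cells have the following two properties.
\begin{enumerate}
\item For each $y\in\Z_r^k$, the number of even cells containing $y$ exceeds the number of odd cells containing $y$ by exactly one.
\item For each $x\in\Z_r^k$, the cells with non-empty $x$-trace, other than the $x$-terminals, can be split into pairs consisting of an even and an odd cell with the same $x$-trace.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $\epsilon$, the cells containing $y$ are the triples $(y-z,\epsilon,|z|\bmod s)$ with $\epsilon_i\le z_i\le s-1$. Their signed count is
$$\sum_\epsilon(-1)^{|\epsilon|}\prod_{i=1}^k(s-\epsilon_i)=\big(s-(s-1)\big)^k=1.$$

For the second part, a cell with non-empty $x$-trace has $t=x+\tau$ for an integer vector $\tau$ with entries in $[1-s,s-1]$. By (\ref{eqr}), distinct integers in this interval are distinct modulo $r$. Hence $\tau$ is unique. For the same reason, if $z,z'\in B_j$, then $t+z=x+z'$ holds in $\Z_r^k$ exactly when $z'-z=\tau$ holds over the integers. Put
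$$K(\theta,\delta)=[\theta+\delta,\theta+s-1]\cap[0,s-1].$$
For every such $\tau$, the $x$-trace of $(x+\tau,\epsilon,a)$ thus consists of the points $x+z'$ with
\begin{equation}\label{eqtrace}
z'_i\in K(\tau_i,\epsilon_i)\mbox{ for all }i,\qquad |z'|\equiv a+\sum_i\tau_i\bmod s.
\end{equation}
We have $K(s-1,1)=\emptyset$, and
$$K(\theta,0)=K(\theta,1)\ \mbox{ for }\theta<0,\qquad K(\theta,0)=K(\theta-1,1)\ \mbox{ for }\theta>0.$$
These equalities pair off all $(\theta,\delta)\in\{1-s,\ldots,s-1\}\times\{0,1\}$ other than $(0,0)$ and $(s-1,1)$.

Given a non-terminal cell with non-empty trace, take the least $i$ with $(\tau_i,\epsilon_i)\ne(0,0)$. Replace $(\tau_i,\epsilon_i)$ by its partner, and adjust $a$ so that $a+\sum_i\tau_i$ is unchanged modulo $s$. This map is an involution and changes the parity. By (\ref{eqtrace}) it preserves the trace.
\end{proof}

\begin{proposition}\label{prographs}
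Take $\iota$ from Lemma~\ref{lemexp}, and let $n\ge(5+10(2r)^k)m$. There are perfect matchings $\mu_x$ of $K_{n,n}$ and graphs $H_y$, for $x,y\in\Gamma$, and a pigeon $u(p)$ for each $p\in\mathcal P$, such that:
\begin{enumerate}
\item Every matching in $H_y$ has at most $n-m/4$ edges.
\item If $y-x\in B$ and $p\in\mu_x\setminus H_y$, then $\sigma(y-x)$ does not house $u(p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The vertices come in one group for each $j\in J$, made of the cells for $j$ and a few \emph{dummies}. A dummy contains no point.
\begin{itemize}
\item For a pigeon $u$, the even cells and five dummies are left vertices. The odd cells are right vertices.
\item For a hole $v$, the odd cells are left vertices. The even cells and $\nu_v$ dummies are right vertices, where $\nu_v$ is the number of pairs $(v,b)$ in the image of $\iota$.
\end{itemize}
Since $\sum_v\nu_v=5m$ and $\sum_js_j\le20m$, each side has $5m+\frac12(2r)^k\sum_js_j\le n$ vertices. Fill both sides up to $n$ with dummies that belong to no group. If the left end of $p$ is in the group of a pigeon, let $u(p)$ be that pigeon. Otherwise choose $u(p)$ arbitrarily.

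Given $y$, call a vertex \emph{active} if it is a cell in some group $j$ and contains $y_j$. Let $H_y$ consist of all edges except those from an active left vertex to an inactive right vertex. The inactive left vertices and the active right vertices together meet every edge of $H_y$. By the first part of Lemma~\ref{lemcells}, there are $\#U-\#V\ge m/4$ more active vertices on the left than on the right. So this vertex cover has size at most $n-m/4$, which proves the first claim.

Given $x$, build $\mu_x$ in three steps.
\begin{itemize}
\item[(a)] Whenever $\iota(u,a)=(v,b)$, join the terminal $(x_u,0,a)$ of group $u$ to the terminal $(x_v,0,b)$ of group $v$.
\item[(b)] In each group $j$, join the pairs that Lemma~\ref{lemcells} provides for $x_j$.
\item[(c)] In each group, match the remaining vertices arbitrarily. Match the vertices outside the groups in a fixed way.
\end{itemize}
Step (a) gives disjoint edges because $\iota$ is injective. It uses five left vertices of group $u$ and $\nu_v$ right vertices of group $v$. The remaining part of each group is thus balanced, and step (c) is possible. The only terminals on the left belong to pigeons, and step (a) uses them all. Hence every left vertex of a group $j$ with non-empty $x_j$-trace is matched in step (a) or (b).

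Now let $y-x\in B$ and $p\in\mu_x\setminus H_y$. The left end of $p$ is active and the right end is not. Let $j$ be the group of the left end. Since $y_j\in x_j+B_j$, the $x_j$-trace of the left end contains $y_j$. So $p$ does not come from step (c). It does not come from step (b) either, because its right end would then have the same trace and be active. Thus $p$ joins $(x_u,0,a)$ to $(x_v,0,b)$, where $u=u(p)$ and $\iota(u,a)=(v,b)$. The first cell is active and the second is not, which means that $\sigma(y-x)_u=a$ and $\sigma(y-x)_v\ne b$. This is the second claim.
\end{proof}

\section{The size of the shares}\label{secsize}
We can now test a scheme against the impure pair.

\begin{proof}[Proof of Theorem~\ref{themain}]
Choose $r\in\{29,31\}$ different from the characteristic, so that (\ref{eqr}) holds. Put
$$k=4\cdot10^8,\qquad\kappa=5+10\cdot62^k,\qquad m=\lfloor n/\kappa\rfloor,\qquad\gamma=\frac1{2\cdot10^6\,\kappa}.$$
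Take $\iota$ from Lemma~\ref{lemexp}, $c$ and $d$ from Proposition~\ref{proword}, and the graphs from Proposition~\ref{prographs}. Once $n$ exceeds an absolute constant, we have $d\ge m/10^6\ge\gamma n$. Since $\#J\le2m$,
$$2e(r-1)\#J/d\le120e\cdot10^6\le k.$$
Moreover $\ev(G_c)\in E_1\setminus E_2$ and $\ev(G_{c_u})\in E(d)$. Theorem~\ref{theimpure} and Lemma~\ref{lemrank} therefore give
\begin{equation}\label{eqgap}
\rank A_c>0,\qquad\rank A_{c_u}\le2^{-d}\rank A_c\quad\mbox{for all }u\in U.
\end{equation}

Each $\mu_x$ is qualified. So there are $\ell\times\lambda_p$ matrices $R_{x,p}$, zero for $p\notin\mu_x$, with $\pi(\vec w)=\sum_pR_{x,p}\vec w_p$ for all $\vec w\in C_1$. Each $H_y$ is forbidden, since $m/4\ge\gamma n$. So $\pi$ has a linear right inverse whose values vanish on $H_y$. Its blocks are $\lambda_p\times\ell$ matrices $T_{y,p}$, zero for $p\in H_y$. For all $x$ and $y$ we obtain
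\begin{equation}\label{equnit}
\sum_{p\in\mathcal P}R_{x,p}T_{y,p}=I_\ell.
\end{equation}

Let $D_p$ be the block matrix whose $(x,y)$ block is $A_c(x,y)R_{x,p}T_{y,p}$. By (\ref{equnit}), $\sum_pD_p=A_c\otimes I_\ell$. If $R_{x,p}T_{y,p}\neq0$, then $p\in\mu_x\setminus H_y$, and we have $A_c(x,y)=A_{c_{u(p)}}(x,y)$. Indeed, both sides vanish when $y-x\notin B$, and otherwise Proposition~\ref{prographs} applies. It follows that
$$D_p=\operatorname{diag}(R_{x,p})_{x\in\Gamma}\cdot\big(A_{c_{u(p)}}\otimes I_{\lambda_p}\big)\cdot\operatorname{diag}(T_{y,p})_{y\in\Gamma}.$$
Taking ranks and using (\ref{eqgap}), we find
$$\ell\rank A_c\le\sum_p\lambda_p\rank A_{c_{u(p)}}\le\lambda\,2^{-d}\rank A_c.$$
Hence $\lambda\ge\ell2^d\ge\ell2^{\gamma n}$.
\end{proof}

In the corollaries we assume $n\ge n_0$. The first concerns ramp schemes, where a set may have partial information. For $A\subseteq\mathcal P$, let $N_A\subseteq\F^\ell$ be the image under $\pi$ of the words that vanish on $A$. The shares of $A$ determine the secret modulo $N_A$ and nothing more, so we say that $A$ \emph{learns} $\ell-\dim N_A$ symbols. For the general passage from partial to perfect linear schemes, see~\cite{JK}.

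\begin{corollary}
Assume that every perfect matching learns at least $\ell_1$ symbols, and that every graph without one learns at most $\ell_2<\ell_1$ symbols. Then $\lambda\ge(\ell_1-\ell_2)2^{\gamma n}$.
\end{corollary}
\begin{proof}
Over the algebraic closure, choose generic subspaces $L_2\subset L_1\subseteq\F^\ell$ of dimensions $\ell_2$ and $\ell_1$. Then $L_1\cap N_A=\{\vec0\}$ for every perfect matching $A$, and $L_2+N_A=\F^\ell$ for every graph $A$ without one. The last equality implies $L_2+(N_A\cap L_1)=L_1$. So Theorem~\ref{themain} applies to the pair $\pi^{-1}(L_2)\subset\pi^{-1}(L_1)$.
\end{proof}

On suitable sparse graphs, the bound is exponential in the number of participants.

\begin{corollary}
There is a graph $H\subseteq\mathcal P$, with degrees bounded by an absolute constant, such that the following holds over every field. If the participants of a linear scheme are the edges of $H$, the subgraphs with a perfect matching are qualified, and all others are forbidden, then $\lambda/\ell\ge2^{\Omega(\#H)}$.
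\end{corollary}
\begin{proof}
Let $H$ be the union of all the matchings $\mu_x$, for both $r=29$ and $r=31$. The groups have bounded size, and each is joined to at most $15$ others. So $H$ has bounded degree and $\#H=O(n)$. Put $\lambda_p=0$ for $p\notin H$. The proof of Theorem~\ref{themain} uses only that the $\mu_x$ are qualified and the $H_y$ are forbidden, and both facts still hold.
\end{proof}

\begin{corollary}\label{cormodels}
For perfect matching in $K_{n,n}$, the least size of a monotone span program over any field is $2^{\Theta(n)}$. The same holds for monotone switching networks and monotone formulas.
\end{corollary}
\begin{proof}
A monotone formula is a series-parallel switching network, and a monotone switching network gives a monotone span program of no larger size~\cite{KW}. So the lower bounds follow from Theorem~\ref{themain} with $\ell=1$. The criterion used for (\ref{equpper}) is a monotone formula of size at most $n^24^n$.
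\end{proof}

Table~\ref{tabcompare} sets these bounds beside the best earlier ones known to us. The earlier entry for networks follows from the depth bound $\Omega(n)$ of~\cite{RW}, because a network of size $N$ can be simulated in monotone depth $O(\log^2N)$. For formulas we obtain only a different proof of the known result.

\begin{table}[ht]
\begin{center}
\begin{tabular}{l|cc}
Monotone model&Earlier lower bound&Corollary~\ref{cormodels}\\
\hline
Span programs, any field&$n^{\Omega(\log n)}$ \cite{PR18}&$2^{\Theta(n)}$\\
Switching networks&$2^{\Omega(\sqrt n)}$ \cite{RW}&$2^{\Theta(n)}$\\
Formulas&$2^{\Omega(n)}$ \cite{RW}&$2^{\Theta(n)}$
\end{tabular}
\end{center}
\caption{The size needed for perfect matching in $K_{n,n}$.}
\label{tabcompare}
\end{table}

\begin{remark}
A scheme for perfect matchings in the complete graph $K_{2n}$ restricts to one for $K_{n,n}$ when the other shares are deleted. So the bound $\lambda\ge\ell2^{\gamma n}$ holds for it as well.
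\end{remark}

\section{Concluding remarks}\label{seccon}
The proof relies on two properties of the polynomials $Q_{j,a}$ at once. Their exponents fill a box whose side is only about half of $r$, so that two translates of the box overlap as they would over the integers. This makes the cells cancel. Their values agree on most of their joint support, which makes the pair impure. Reconciling the two required a large $k$, and the resulting $\gamma$ is extremely small. The correct constant in the exponent remains to be found.

Linearity enters through (\ref{equnit}). Whether perfect matching has efficient non-linear schemes is still open. The theorem also gives no new bound for monotone circuits.

\appendix

\section{Proof of Lemma~\ref{lemexp}}\label{app}
\begin{proof}
Choose a uniformly random map $\phi$ from $U\times\Z_5$ to a set of size $\lceil m/3\rceil$. Fix $I\subseteq U$ of size $i$ with $1\le i\le h$, and reveal the $5i$ values of $\phi$ on $I\times\Z_5$ one at a time. Given the past, each value repeats an earlier one with probability at most $15i/m$. If there are fewer than $3i$ distinct values, then at least $2i$ repetitions occur. This has probability at most $2^{5i}(15i/m)^{2i}$. There are at most $(em/i)^i$ sets of size $i$, and
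$$\sum_{i=1}^h\Big(\frac{7200\,e\,i}{m}\Big)^i\le\sum_{i\ge1}3^{-i}<1.$$
So for some $\phi$, every such $I$ gives at least $3\#I$ distinct values.

Split each fibre of this $\phi$ into as few sets of size at most $15$ as possible, and let $V$ be the collection of these sets. Then $\#V\le5m/15+\lceil m/3\rceil\le3m/4$. Labelling the members of each set by distinct elements of $\Z_{15}$ defines the injection $\iota$.

A set $I$ with $\#I\le h$ is still adjacent to at least $3\#I$ holes. Suppose that $t$ of them contain exactly one element of $I\times\Z_5$. Then $5\#I\ge t+2(3\#I-t)$, so $t\ge\#I$. These $t$ holes are private for $I$.
\end{proof}

\end{document}
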